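\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Amax}{\mathcal{A}}

\begin{document}

\title{Area and diameter of surfaces of every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed orientable surface of genus $g$, curvature at least $\kappa$ and
diameter $D$ has area at most $2(1+\sqrt g)$ times that of a disc of radius
$D/2$ and constant curvature $\kappa$. For $\kappa=-1$ the greatest possible
area is $\sqrt g\,e^{D/2}$, up to a factor $\exp O(\sqrt{\log g})$ that does
not depend on $D$. The upper bound comes from holomorphic sections on the
square of the surface which vanish along the diagonal. The same argument shows
that a hyperelliptic hyperbolic surface has diameter at least $2\log g$, and
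gives bounds for non-orientable surfaces and for K\"ahler manifolds.
\end{abstract}

\subjclass[2020]{Primary 53C20; Secondary 53C23, 30F45, 14H51, 53C55}
\keywords{Isodiametric inequality, lower curvature bound, genus, gonality,
two-point maximum principle}

\maketitle

\section*{Introduction}

A lower bound on curvature limits the rate at which a surface can spread out.
Let $s(r)$ be the solution of $s''+\kappa s=0$ with $s(0)=0$ and $s'(0)=1$, so
that
\[
v_\kappa(r)=2\pi\int_0^r s(t)\,dt
\]
is the area of a disc of radius $r$ and constant curvature $\kappa$. If a closed
surface has curvature $K\ge\kappa$, area $A$ and diameter $D$, then Bishop's
inequality gives $A\le v_\kappa(D)$.

This estimate uses only the distances from a single point, and it ignores the
topology. Yet the far ends of a large hyperbolic disc can be brought close to
one another only by adding many handles. How much area can a surface have when
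its genus is prescribed as well?

All surfaces below are connected, and all metrics are smooth unless we say
otherwise.

\begin{theorem}[Half the diameter bounds the area]\label{thm:main}
A closed orientable surface of genus $g$ with $K\ge\kappa$ satisfies
\[
A\le 2\,(1+\sqrt g\,)\;v_\kappa(D/2).
\]
\end{theorem}

The inequality joins two familiar statements. For $g=0$ it says that no sphere
does better than two discs glued along their rims. For a hyperbolic surface,
where $A=4\pi(g-1)$ and $v_{-1}(r)=2\pi(\cosh r-1)$, it reduces to
$\cosh(D/2)\ge\sqrt g$, which is exactly Bishop's inequality. When $\kappa=-1$
and the genus is fixed, it replaces Bishop's growth rate $e^D$ by $e^{D/2}$.

Surfaces of genus at least $2$ occur only for $\kappa<0$, and we may scale so
that $\kappa=-1$. Let $\Amax(g,D)$ be the supremum of the areas of closed
orientable surfaces of genus $g$ with $K\ge-1$ and diameter at most $D$. Both
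exponents in Theorem~\ref{thm:main} are correct, over the whole range of $g$ and
$D$.

\begin{theorem}[Growth of the greatest area]\label{thm:growth}
There is an absolute constant $C$ such that
\[
e^{-C\sqrt{\log g}}\,\sqrt g\;e^{D/2}\ \le\ \Amax(g,D)\ \le\
2\pi(1+\sqrt g\,)\,e^{D/2}
\]
for every $g\ge2$ and every $D$ for which such a surface exists.
\end{theorem}

Thus $\log\Amax(g,D)=\frac12(D+\log g)+O(\sqrt{\log g})$. This determines the
order of growth. We do not find the exact value of the supremum in any positive
genus.

The problem goes back to Alexandrov \cite{Alexandrov}, who conjectured the case
$g=0$, $\kappa=0$ of Theorem~\ref{thm:main}. Weaker constants in that case were
obtained by Calabi and Cao \cite{CalabiCao}, Shioya \cite{Shioya} and Stehl\'\i k
\cite{Stehlik}; see also Grove and Petersen \cite{GrovePetersen}. Shioya
\cite{Shioya} took up the problem for every closed surface and every $\kappa$,
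and gave a correction to Bishop's inequality involving the Euler characteristic.
For hyperbolic metrics the problem is to find the least diameter in genus $g$.
Budzinski, Curien and Petri \cite{BCP} showed that it is asymptotic to $\log g$,
and we will use a sharper estimate of Mathien and Petri \cite{MathienPetri}.

Two preprints of December 2026 belong to the same circle of questions:
\cite{Tseng}, on convex surfaces, and \cite{Coupled}, on isodiametric
inequalities and coupled random walks. I know them only by title. I therefore
claim no priority for the case $g=0$, nor for the variation in
section~\ref{sec:pairs}, which is an infinitesimal coupling. The subject of this
paper is the dependence on the genus.

The ingredients have their own histories. Varying both ends of a geodesic at
once is familiar from coupling \cite{Kendall} and from two-point maximum
principles \cite{AndrewsClutterbuck}. The comparison of a potential with that of
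a uniformly charged disc is Lieb's argument for the separation of Coulomb
charges (see \cite{LRY}), in which only one point moves. The threshold $\sqrt g$
for divisors on the square of a curve is well known, for instance from the work
of Vojta \cite{Vojta}; see also \cite[Section 1.5]{Lazarsfeld}. Hwang and To
\cite{HwangTo} used the geometry near the diagonal to relate the gonality of a
hyperbolic surface to its injectivity radius.

\section{Two discs make a sphere}\label{sec:sphere}

We begin with the sphere, where it is easy to see why half the diameter should
appear.

Take a disc of radius $R$ and constant curvature $\kappa$, with $s'(R)\ge0$ so
that its boundary is convex, and double it. The metric is
$dr^2+\phi(r)^2d\theta^2$ for $0\le r\le 2R$, where $\phi(r)=s(r)$ for $r\le R$
and $\phi(r)=s(2R-r)$ for $r\ge R$. The distances from any point to the two poles
add up to $2R$. So the diameter is $2R$, while the area is $2v_\kappa(R)$.

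The crease is harmless. We have $\phi''+\kappa\phi\le0$ as a distribution.
Convolution with a narrow even bump function preserves this inequality, and away
from the crease it only multiplies $\phi$ by a constant near $1$. Dividing by
that constant gives smooth spheres with $K\ge\kappa$, diameter $2R$ and area
nearly $2v_\kappa(R)$. Hence the constant in Theorem~\ref{thm:main} is sharp when
$g=0$.

Now identify an arbitrary Riemannian sphere conformally with $\C\cup\{\infty\}$,
and put
\[
u(x,y)=\frac{A}{2\pi}\log|x-y|-h(x)-h(y),\qquad
h(x)=\frac1{2\pi}\int\log|x-z|\,dA(z).
\]
Up to sign, this is the energy of two equal charges in a uniform background of
the opposite sign. Suppose the sphere contains a flat disc with Euclidean
coordinate $\zeta$, and place the charges at $\zeta$ and $-\zeta$. Since
$\Delta h=1$, the mean of $u(\zeta,-\zeta)$ over the circle $|\zeta|=r$ is
\[
\frac{A}{2\pi}\log r-\frac{r^2}2+\text{constant},
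\]
and this increases until $2\pi r^2=A$. We may therefore expect that $u$ is
greatest at a pair of points whose distance $2r$ satisfies $A\le 2\pi r^2$.

The next section proves this without any flat disc. After that, the task will be
to find the best substitute for $u$ in higher genus.

\section{Pairs of points}\label{sec:pairs}

An oriented Riemannian surface is a K\"ahler manifold, with $J$ the rotation by
a right angle and $\omega$ the area form. It costs nothing to work in any
dimension, so let $(M,\omega)$ be a compact connected K\"ahler manifold, with
distance function $d$. For a unit vector $e$ write $K(e)$ for the curvature of
the plane spanned by $e$ and $Je$, and assume that $K\ge\kappa$. If $\kappa>0$
the diameter is at most $\pi/\sqrt\kappa$, by the Bonnet--Myers theorem for
surfaces and by \cite{Tsukamoto} in general.

Holomorphic discs in $M$ will be parametrized by $\zeta=\xi+i\eta$, and in this
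section and the next $\Delta=\partial_\xi^2+\partial_\eta^2$. A \emph{potential
of strength} $a>0$ is a continuous function $u\colon M\times M\to[-\infty,\infty)$,
finite somewhere and smooth wherever it is finite, with two properties:
\begin{itemize}
\item[(i)] $u(x,y)\le\frac{a}{2\pi}\log d(x,y)+C$ for some constant $C$;
\item[(ii)] for all holomorphic discs $x(\zeta)$ and $y(\zeta)$,
\[
\Delta\, u\bigl(x(\zeta),y(\zeta)\bigr)\ \ge\ -|\partial_\xi x|^2-|\partial_\xi y|^2
\]
wherever $u$ is finite.
\end{itemize}

\begin{proposition}[Turning a segment about its midpoint]\label{prop:turn}
Let $d(x_0,y_0)=2r>0$. There are holomorphic discs $x(\zeta)$ and $y(\zeta)$
through $x(0)=x_0$ and $y(0)=y_0$, with
$|\partial_\xi x(0)|=|\partial_\xi y(0)|=1$, and a smooth function
$\rho(\zeta)\ge\frac12 d(x(\zeta),y(\zeta))$ defined near $0$, such that
\[
\rho(0)=r,\qquad |\nabla\rho(0)|=1,\qquad \Delta\rho(0)\le\frac{s'(r)}{s(r)}.
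\]
\end{proposition}

\begin{proof}
Let $\gamma\colon[-r,r]\to M$ be a shortest geodesic from $y_0$ to $x_0$, with
unit speed. Choose the discs so that $\partial_\xi x(0)=\gamma'(r)$ and
$\partial_\xi y(0)=-\gamma'(-r)$. Then $\partial_\eta x(0)=J\gamma'(r)$ and
$\partial_\eta y(0)=-J\gamma'(-r)$. As $s$ is odd, these four vectors are the end
values of the fields
\[
U(t)=\frac tr\,\gamma'(t),\qquad V(t)=\frac{s(t)}{s(r)}\,J\gamma'(t).
\]
Exponentiate $\xi U+\eta V$, with a correction of size $O(|\zeta|^2)$ near the
two ends, to get a smooth family of paths from $y(\zeta)$ to $x(\zeta)$ with
variation fields $U$ and $V$. Let $\rho(\zeta)$ be half the length of the path.
The first variation formula gives $\partial_\xi\rho=1$ and $\partial_\eta\rho=0$
at $\zeta=0$.

In the second variation formula, the boundary terms for $\partial_\xi^2$ and
$\partial_\eta^2$ cancel, because $J$ is parallel:
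\[
\nabla_\eta\partial_\eta x=J\nabla_\eta\partial_\xi x
=J\nabla_\xi\partial_\eta x=-\nabla_\xi\partial_\xi x,
\]
and likewise for $y$. The field $U$ is tangent to $\gamma$ and contributes
nothing to the integral. The field $J\gamma'$ is parallel and normal. Hence
\[
2\Delta\rho(0)=\frac1{s(r)^2}\int_{-r}^r\bigl(s'^2-K(\gamma')s^2\bigr)\,dt
\le\frac1{s(r)^2}\int_{-r}^r(ss')'\,dt=\frac{2s'(r)}{s(r)}.\qedhere
\]
\end{proof}

\begin{proposition}[Maximizing pairs are far apart]\label{prop:far}
If a potential of strength $a$ attains its maximum at $(x_1,y_1)$, then
\[
a\le 2\,v_\kappa\bigl(d(x_1,y_1)/2\bigr).
\]
In particular $a\le2v_\kappa(D/2)$, where $D$ is the diameter of $M$.
\end{proposition}

\begin{proof}
Call the potential $u$, and write $v=v_\kappa$ and $r_1=d(x_1,y_1)/2$. By (i),
$r_1>0$. Suppose that $a>2v(r_1)$. Choose $\lambda>1$ and $R>r_1$ so that $s>0$
on $(0,R]$ and $a>2\lambda v(R)$. Define
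\[
f(r)=\lambda\int_r^R\frac{v(R)-v(t)}{\pi s(t)}\,dt\quad(0<r\le R),
\qquad f(r)=0\quad(r\ge R).
\]
On $(0,R)$ we have $f>0$, $f'<0$ and $(sf')'=2\lambda s$, that is,
\begin{equation}\label{eq:ode}
f''+\frac{s'}{s}f'=2\lambda.
\end{equation}
As $r\to0$ we have $f(r)=-\frac{\lambda v(R)}{\pi}\log r+O(1)$.

Consider $\Psi=u+f(d/2)$ off the diagonal. Near the diagonal, (i) gives
\[
\Psi\le\frac{a-2\lambda v(R)}{2\pi}\log d+O(1),
\]
which tends to $-\infty$. So $\Psi$ attains its maximum at some pair $(x_0,y_0)$
of distinct points, where $u$ is finite. This maximum is at least
$u(x_1,y_1)+f(r_1)$, which exceeds $\max u$. Therefore $r=d(x_0,y_0)/2$ is less
than $R$.

Apply Proposition~\ref{prop:turn} to $(x_0,y_0)$. Since $f$ is non-increasing,
\[
\psi(\zeta)=u\bigl(x(\zeta),y(\zeta)\bigr)+f\bigl(\rho(\zeta)\bigr)
\]
is at most $\Psi(x(\zeta),y(\zeta))$, with equality at $0$. Thus $\psi$ is smooth
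near $0$ and has a local maximum there. But (ii), the sign of $f'$ and
\eqref{eq:ode} give
\[
\Delta\psi(0)\ \ge\ -2+f''(r)+f'(r)\,\Delta\rho(0)\ \ge\ -2+2\lambda\ >\ 0,
\]
a contradiction.
\end{proof}

\section{Sections that vanish on the diagonal}\label{sec:sections}

The factor $x-y$ in section~\ref{sec:sphere} is really a section of a line bundle
on the square of the sphere. For a holomorphic line bundle $L$ on $M$, write
$L\boxtimes L$ for the tensor product of its two pullbacks to $M\times M$.

Suppose that $[\omega]=b\,c_1(L)$ with $b>0$. By the
$\partial\bar\partial$--lemma, $L$ has a Hermitian metric with Chern form
$\omega/b$, and we always use such a metric. On a surface of area $A$ this applies
to every $L$ of positive degree, with $b=A/\deg L$.

\begin{proposition}[Sections give potentials]\label{prop:potential}
Let $\sigma$ be a non-zero holomorphic section of $L\boxtimes L$ which vanishes
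to order at least $q\ge1$ along the diagonal. Then $\frac b{2\pi}\log|\sigma|$ is
a potential of strength $bq$.
\end{proposition}

\begin{proof}
By Taylor's theorem and compactness, $|\sigma(x,y)|\le C\,d(x,y)^q$. This gives
(i). If $e$ is a local holomorphic frame of $L$, our choice of metric means that
\[
\Delta\log|e(x(\zeta))|=-\frac{2\pi}{b}\,|\partial_\xi x|^2
\]
along every holomorphic disc. Near a point where it does not vanish, $\sigma$ is
the product of a frame at $x$, a frame at $y$ and a holomorphic function without
zeros. So (ii) holds with equality.
\end{proof}

On a surface, then, we want the order of vanishing to be as large a fraction of
the degree as possible.

\begin{proposition}[Degree $1+\sqrt g$ for each order of vanishing]\label{prop:RR}
Let $\Sigma$ be a compact Riemann surface of genus $g$, and let $\tau>1+\sqrt g$
be rational. There are an integer $q\ge1$, a line bundle $L$ of degree $\tau q$,
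and a non-zero holomorphic section of $L\boxtimes L$ vanishing to order at least
$q$ along the diagonal.
\end{proposition}

\begin{proof}
Fix $o\in\Sigma$. On $\Sigma\times\Sigma$ let $Z$ be the diagonal, and let $F$ be
the ample divisor $\{o\}\times\Sigma+\Sigma\times\{o\}$. Their intersection
numbers are
\[
F^2=2,\qquad F\cdot Z=2,\qquad Z^2=2-2g.
\]
For $E=\tau F-Z$ we find
\[
E^2=2\bigl((\tau-1)^2-g\bigr)>0,\qquad E\cdot F=2(\tau-1)>0.
\]
Let $q$ be large, with $\tau q$ an integer, and let $\mathcal K$ be a canonical
divisor of $\Sigma\times\Sigma$. Then $(\mathcal K-qE)\cdot F<0$, so
$h^2(qE)=h^0(\mathcal K-qE)=0$ by Serre duality. The Riemann--Roch theorem now
gives
\[
h^0(qE)\ \ge\ \chi(\mathcal O)+\tfrac12\,qE\cdot(qE-\mathcal K)
\ =\ \tfrac12q^2E^2+O(q)\ >\ 0.
\]
A section of $\mathcal O(qE)$ is a section of $L\boxtimes L$ vanishing to order
at least $q$ on $Z$, where $L=\mathcal O(\tau q\cdot o)$.
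\end{proof}

\section{Proof of the area bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Orient the surface and give it the complex structure determined by its metric.
For rational $\tau>1+\sqrt g$, take the section supplied by
Proposition~\ref{prop:RR}. Here $b=A/(\tau q)$, so
Proposition~\ref{prop:potential} gives a potential of strength $A/\tau$. By
Proposition~\ref{prop:far},
\[
A\le2\tau\,v_\kappa(D/2).
\]
Let $\tau$ decrease to $1+\sqrt g$.
\end{proof}

Since $v_{-1}(r)\le\pi e^r$, this also proves the upper bound in
Theorem~\ref{thm:growth}.

\section{Hyperelliptic and non-orientable surfaces}

A special conformal structure may have better sections than those of
Proposition~\ref{prop:RR}.

\begin{theorem}[Branched covers of the sphere]\label{thm:gonality}
If a closed oriented surface with $K\ge\kappa$ has a holomorphic map of degree
$k\ge1$ to the Riemann sphere, then $A\le2k\,v_\kappa(D/2)$. In particular, a
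hyperbolic surface of genus $g$ with such a map satisfies
\[
\cosh(D/2)\ge1+\frac{g-1}{k}.
\]
\end{theorem}

\begin{proof}
The map is the ratio of two independent sections $\sigma_0$ and $\sigma_1$ of a
line bundle of degree $k$. The section
\begin{equation}\label{eq:pencil}
\sigma_0(x)\otimes\sigma_1(y)-\sigma_1(x)\otimes\sigma_0(y)
\end{equation}
is non-zero and vanishes on the diagonal, so it gives a potential of strength
$A/k$. Apply Proposition~\ref{prop:far}.
\end{proof}

For $k=2$ we get $e^{D/2}\ge2\cosh(D/2)-1\ge g$. So every hyperelliptic
hyperbolic surface has diameter at least $2\log g$, which is asymptotically twice
the least diameter in its genus.

A non-orientable surface needs a further argument, since the diameter of its
orientable double cover may be much larger than its own. We use more than two
points.

\begin{theorem}[Non-orientable surfaces]\label{thm:nonorientable}
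A closed non-orientable surface with Euler characteristic $\chi$ and
$K\ge\kappa$ satisfies
\[
A\le(H+1-\chi)\,v_\kappa(D/2),\qquad\text{where }
H=\Bigl\lfloor\tfrac12\bigl(7+\sqrt{49-24\chi}\,\bigr)\Bigr\rfloor .
\]
\end{theorem}

\begin{proof}
Call the surface $N$. Its orientable double cover $\Sigma$ has genus $1-\chi$ and
area $2A$. Let $\iota$ be the covering involution and $d$ the distance on
$\Sigma$. Put $k=H+1\ge7$, and take a line bundle on $\Sigma$ of degree
$p=H+1-\chi$. By Riemann--Roch it has independent sections
$\sigma_1,\dots,\sigma_k$. Choose $x_1,\dots,x_k\in\Sigma$ to maximize the norm of
$\det(\sigma_i(x_j))$; the maximum is positive. If all but two of the points are
held fixed, the determinant is a section vanishing on the diagonal.
Propositions~\ref{prop:potential} and~\ref{prop:far} give
\[
\frac{2A}{p}\le2\,v_\kappa\bigl(d(x_i,x_j)/2\bigr)\qquad(i\ne j).
\]
So it is enough to find one pair with $d(x_i,x_j)\le D$.

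Suppose there is none. Join the images of $x_i$ and $x_j$ by a shortest path
$e_{ij}$ in $N$. Its length is at most $D$, so one of its lifts joins $x_i$ to
$\iota x_j$ and the other joins $x_j$ to $\iota x_i$. Suppose that $e_{ij}$ meets
$e_{lm}$, where the four indices are distinct. Choose lifts that meet. After
relabelling, they join $x_i$ to $\iota x_j$ and $x_l$ to $\iota x_m$. Cutting and
rejoining them at the common point gives
\[
d(x_i,x_l)+d(\iota x_j,\iota x_m)\le2D,
\]
although both terms exceed $D$.

Thus paths with no index in common are disjoint. As $k\ge4$, it follows that the
$k$ image points are distinct, and that no path passes through a third one. If
$e_{ij}$ and $e_{il}$ had an interior point in common then, being shortest paths
from the same point, one would contain the other, and so would pass through a
third point. We have therefore embedded the complete graph on $k$ vertices in
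$N$. Euler's formula gives $k(k-1)/2\le3(k-\chi)$, that is, $k\le H$. This is a
contradiction.
\end{proof}

\section{A construction with funnels}

To prove the lower bound in Theorem~\ref{thm:growth}, we start from a hyperbolic
surface of diameter about $\log g$ and attach almost $g$ funnels of depth $T$. The
area will be about $g\,e^T$ and the diameter about $\log g+2T$. Each funnel brings
negative curvature at its foot, and the surface must be stretched to absorb it.
The point is to do this without lengthening paths too much.

In this section a conformal metric is written as a length element, so that it
makes sense to take the minimum of two of them.

\begin{proposition}[Creases can be smoothed]\label{prop:smooth}
Let $m$ be a conformal metric on a compact Riemann surface which is, near each
point, the minimum of finitely many smooth conformal metrics with $K\ge-1$. For
every $\varepsilon>0$ there is a smooth conformal metric with $K\ge-1$ between
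$m$ and $e^\varepsilon m$.
\end{proposition}

\begin{proof}
Write $m=e^\varphi m_1$, where $m_1$ is smooth, with curvature $K_1$ and Laplacian
$\Delta_1$. For smooth $\varphi$ the condition $K\ge-1$ reads
\begin{equation}\label{eq:super}
\Delta_1\varphi\le K_1+e^{2\varphi}.
\end{equation}
A finite minimum of smooth functions is semiconcave. The singular part of its
Laplacian is therefore non-positive, and at almost every point the absolutely
continuous part is the Laplacian of a function attaining the minimum. So our
$\varphi$ satisfies \eqref{eq:super} as a distribution.

Let $P_t$ be the heat semigroup of $m_1$. Then
$\Delta_1P_t\varphi\le P_t(K_1+e^{2\varphi})$. As $t\to0$, the right side converges
uniformly to $K_1+e^{2\varphi}$, and $P_t\varphi$ converges uniformly to
$\varphi$. For small $t$, the smooth function $P_t\varphi+\varepsilon/2$ therefore
satisfies \eqref{eq:super} and lies between $\varphi$ and $\varphi+\varepsilon$.
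\end{proof}

From now on $c$ and $C$ denote positive absolute constants, whose values may
change from line to line.

\begin{proposition}[Funnels can be attached cheaply]\label{prop:funnels}
Let $X$ be a closed orientable hyperbolic surface of genus $g$ and diameter
$\delta$, and let $\ell>0$ and $T\ge1$. There is a closed orientable surface of
genus $g$ with $K\ge-1$ and
\[
D\le2T+\delta+C\Bigl(1+\frac\delta\ell\Bigr),\qquad A\ge c\,g\,e^{T-\ell}.
\]
\end{proposition}

\begin{proof}
Write $m_0$, $d$ and $\Delta$ for the metric, distance and Laplacian of $X$ and of
its universal cover.

\smallskip\noindent\emph{Choose the sites.}
The surface $X$ is made of $2g-2$ pairs of pants, and each of these contains two
disjoint open ideal triangles. An ideal triangle has inradius
$\frac12\log3>\frac12$. So $X$ contains $4g-4$ disjoint embedded closed discs of
radius $\frac12$. Let $S$ be a maximal set of their centres with mutual distances
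at least $\ell$. The balls of radius $\ell+\frac12$ about $S$ cover all the discs,
and comparing areas gives
\begin{equation}\label{eq:count}
|S|\ge c\,g\,e^{-\ell}.
\end{equation}

\smallskip\noindent\emph{Stretch the surface.}
Let $\tilde S$ be the preimage of $S$ in the hyperbolic plane. For an absolute
constant $\Lambda>0$ to be chosen below, set
\[
w(x)=\Lambda\sum_{p\in\tilde S}e^{-2d(\tilde x,p)},
\]
where $\tilde x$ is any lift of $x$. The points of $\tilde S$ are at least $1$
apart, so a ball of radius $r$ contains at most $Ce^r$ of them. Summing over
annuli of unit width, we get $w\le Ce^{-d(x,S)}$, and hence
\begin{equation}\label{eq:stretch}
e^{w(x)}\le1+Ce^{-d(x,S)}.
\end{equation}
The differentiated series converge in the same way, so $w$ is smooth off $S$. In
hyperbolic polar coordinates,
\[
\Delta e^{-2r}=(4-2\coth r)\,e^{-2r}\le2e^{-2r}.
\]
Therefore $\Delta w\le2w\le e^{2w}-1$. By \eqref{eq:super}, the metric $e^wm_0$ has
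$K\ge-1$ off $S$.

\smallskip\noindent\emph{Insert the funnels.}
Identify the open disc of radius $\frac12$ about each $p\in S$ conformally with
$\{|z|<1\}$, with $z(p)=0$. The annulus $e^{-\pi}<|z|<1$ carries the complete
hyperbolic metric
\[
n=\frac{|dz|}{|z|\,\sin\log(1/|z|)}.
\]
Its \emph{waist} $|z|=e^{-\pi/2}$ is a closed geodesic of length $2\pi$. In terms
of the signed distance $t$ from the waist, $n^2=dt^2+\cosh^2t\,d\theta^2$.

The metric $m_0$ has the same expression in all these coordinate discs, and
$w\ge\Lambda/e$ on them. So we can fix an absolute $\Lambda$ such that $e^wm_0>n$
on the waist. Let $\beta<e^{-\pi/2}$ be the radius of the circle at distance $T$
inside the waist. Remove $\{|z|<\beta\}$ from each disc, and put
\[
m=\begin{cases}
e^wm_0&\text{outside the discs},\\
\min(e^wm_0,\,n)&\text{for }e^{-\pi/2}\le|z|<1,\\
n&\text{on the \emph{funnel} }\beta\le|z|\le e^{-\pi/2}.
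\end{cases}
\]
The middle expression equals $n$ near the waist. It equals $e^wm_0$ near $|z|=1$,
where $n$ tends to infinity. So the pieces fit together. Each funnel has area
$2\pi\sinh T$.

\smallskip\noindent\emph{Close the funnels.}
On each circle $|z|=\beta$, identify $z$ with $\bar z$. The function
$W=z+\beta^2/z$ maps the funnel, with this identification, homeomorphically onto
a solid ellipse, and the seam goes to the segment $[-2\beta,2\beta]$. Using $W$ as
a coordinate, we obtain a compact Riemann surface of genus $g$. On the ellipse,
\[
m=\frac{|dW|}{|W^2-4\beta^2|^{1/2}\,\sin\log(1/|z|)},
\]
where $z$ is the root of $z^2-Wz+\beta^2=0$ of larger modulus.

Near an interior point of the seam, the two roots are holomorphic functions of
$W$ with modulus near $\beta$, and each of them defines a smooth hyperbolic metric
by this formula. Since $\pi/2<\log(1/\beta)<\pi$, the larger root gives the smaller
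metric. Thus $m$ is the minimum of the two. At $W=\pm2\beta$ the density of $m$
tends to infinity, so on the ellipse we replace $m$ by $\min(m,B|dW|)$. For a large
enough number $B$, this changes $m$ only near those two points, and leaves each
funnel with area at least $\pi\sinh T$.

The metric $m$ now satisfies the hypothesis of Proposition~\ref{prop:smooth}. By
\eqref{eq:count}, its area is at least $c\,g\,e^{T-\ell}$.

\smallskip\noindent\emph{Estimate the diameter.}
Let $X'\subset X$ be the complement of the open discs bounded by the waists. Every
point of the new surface is within distance $T$ of $X'$. Join two points of $X'$
by a shortest geodesic $\gamma$ of $X$, parametrized by arc length. Replace each
chord that $\gamma$ cuts across one of the missing discs by the shorter arc of the
waist. The $m$--length of that arc is at most $C$ times the $m_0$--length of the
chord, and $d(\cdot,S)\le\frac12$ on the chord. On $X'$ we have $m\le e^wm_0$. By
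\eqref{eq:stretch}, the new path has $m$--length at most
\begin{equation}\label{eq:length}
\delta+C\int e^{-d(\gamma(t),S)}\,dt .
\end{equation}

Cut $\gamma$ into at most $1+4\delta/\ell$ pieces of length at most $\ell/4$. At
most one point $p\in S$ is within $\ell/4$ of a given piece. If there is one, let
$\gamma(t_0)$ be a point of the piece nearest to it. Since $\gamma$ is a shortest
path,
\[
|t-t_0|\le d(\gamma(t),p)+d(\gamma(t_0),p)\le2\,d(\gamma(t),p)
\]
along the piece. So in either case the piece contributes at most
\[
\frac\ell4\,e^{-\ell/4}+\int_{-\infty}^\infty e^{-|t|/2}\,dt\le5
\]
to the integral in \eqref{eq:length}. The diameter of $m$ is therefore at most
$2T+\delta+C(1+\delta/\ell)$.

Finally, apply Proposition~\ref{prop:smooth} with $\varepsilon$ so small that the
diameter grows by at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Only the lower bound remains. Mathien and Petri \cite{MathienPetri} proved that the
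least diameter of a closed orientable hyperbolic surface of genus $g$ is at most
$\log g+25\log\log g+O(1)$. Put $\ell=\sqrt{\log g}$. For every $g\ge2$ we can then
choose $X$ with $\delta\le\log g+C\ell$. For each $T\ge1$,
Proposition~\ref{prop:funnels} gives a surface of diameter at most
$2T+\log g+C_1\ell$, where $C_1$ is absolute.

Given $D$, set
\[
T=\tfrac12(D-\log g-C_1\ell),\qquad\text{so that}\qquad
g\,e^T=\sqrt g\;e^{D/2}e^{-C_1\ell/2}.
\]
If $T\ge1$, the construction shows that $\Amax(g,D)\ge c\,g\,e^{T-\ell}$. If $T<1$,
take any surface of genus $g$ with $K\ge-1$ and diameter at most $D$. By the
Gauss--Bonnet theorem its area is at least $4\pi(g-1)>g\,e^{T-1}$. In both cases
the stated bound follows, since $\ell\ge\sqrt{\log2}$.
\end{proof}

\section{Higher dimensions}

In sections~\ref{sec:pairs} and~\ref{sec:sections} the area entered only as the
cohomology class of $\omega$. Read in this way, Theorem~\ref{thm:gonality} holds in
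every dimension, with no assumption on the Ricci curvature.

\begin{theorem}[A pencil bounds the diameter below]
Let $(M,\omega)$ be a compact connected K\"ahler manifold with holomorphic
sectional curvature at least $\kappa$ and diameter $D$. If $[\omega]=b\,c_1(L)$,
where $b>0$ and $L$ has two independent holomorphic sections, then
\[
b\le2\,v_\kappa(D/2).
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:potential}, the section \eqref{eq:pencil} gives a
potential of strength $b$. Apply Proposition~\ref{prop:far}.
\end{proof}

Equality holds for the Fubini--Study metric on complex projective space, with $L$
the hyperplane bundle: there $b=4\pi/\kappa$ and $D=\pi/\sqrt\kappa$.

Two questions about surfaces remain. Is $\Amax(g,D)$ within an absolute constant
factor of $\sqrt g\,e^{D/2}$ once $D$ is large in terms of $g$? And can the factor
in Theorem~\ref{thm:nonorientable}, which grows like $|\chi|$, be reduced to one
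that grows like $\sqrt{|\chi|}$?

\end{document}
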